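\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{gridthm}{Quantitative Grid Theorem}
\newtheorem*{mainthm}{Theorem~\ref{main}}

\DeclareMathOperator{\Odd}{Odd}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\newcommand{\del}{\setminus}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\sloppy

\title{A single-exponential grid theorem for vertex-minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that excluding an $h$-vertex circle graph as a vertex-minor bounds rank-width by $2^{h^{O(1)}}$. Any bound of the form $2^{o(h)}$ would improve the best known bound on vertex-minor Ramsey numbers.
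\end{abstract}

\maketitle

\section{Introduction}

Our main result is an effective form of the grid theorem for vertex-minors.

\begin{theorem}
\label{main}
There is a constant $c$ such that, if $H$ is a circle graph with $h$ vertices, then each graph that does not have $H$ as a vertex-minor has rank-width at most $2^{ch^{37}}$.
\end{theorem}

\noindent Definitions can be found in Sections~\ref{sec:prelim} and~\ref{sec:circle}. Vertex-minors are taken up to isomorphism. No effort has been made to lower the exponent $37$.

That the rank-width is bounded by \emph{some} function of $H$ is the theorem of Geelen, Kwon, McCarty, and Wollan~\cite{GKMW}. Their proof uses Ramsey's Theorem inside a recursion whose depth grows with $H$, and the function it yields outgrows every tower of exponentials of fixed height. We know of no better bound in the literature. Read in the other direction, Theorem~\ref{main} says the following.

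\begin{corollary}
There is a constant $\varepsilon>0$ such that a graph of rank-width $k\ge 2$ has every circle graph with at most $\varepsilon(\log k)^{1/37}$ vertices as a vertex-minor.
\end{corollary}

For graph minors, the corresponding step from the Grid Theorem of Robertson and Seymour~\cite{RS} to a single-exponential bound was taken by Robertson, Seymour, and Thomas~\cite{RST}.

\begin{gridthm}
A graph with no $n\times n$ grid minor has tree-width at most $20^{2n^5}$.
\end{gridthm}

The comparability grids of~\cite{GKMW} are circle graphs, so Theorem~\ref{main} gives the same kind of statement for them: rank-width $2^{O(n^{74})}$ forces the $n\times n$ comparability grid as a vertex-minor.

Chekuri and Chuzhoy~\cite{CC} later made the bound for graph minors polynomial. We do not achieve this for vertex-minors, where there is an obstacle that graph minors do not have. Let $R_{\mathrm{vm}}(n)$ be the least number of vertices that forces the edgeless $n$-vertex graph as a vertex-minor. Ascoli, B.~Frederickson, S.~Frederickson, McFarland, and Post~\cite{AFFMP} proved that $R_{\mathrm{vm}}(n)\le 2^n-1$, and proposed the following.

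\begin{conjecture}
\label{conj}
The function $R_{\mathrm{vm}}$ is bounded by a polynomial.
\end{conjecture}

\noindent Edgeless graphs are circle graphs. By Proposition~\ref{barrier}, a polynomial bound in Theorem~\ref{main} would prove Conjecture~\ref{conj}, and even a bound of $2^{o(h)}$ would improve the known estimate for $R_{\mathrm{vm}}$.

Our proof does not use the theorem of~\cite{GKMW}, but it borrows the argument about twins from the Disentangling Lemma of that paper. There are two main new tools. The Hub Lemma (Lemma~\ref{hub}) produces either a vertex whose neighbourhood has a prescribed order of magnitude, or many vertices whose neighbourhoods can never be made small. From either outcome we obtain the incidence matrix of a complete graph as a submatrix of the adjacency matrix, with no control over the adjacencies among the vertices that represent its edges. The second tool (Lemmas~\ref{dichotomy} and~\ref{wallform}) treats those adjacencies as a bilinear form on a cycle space and deals with them at polynomial cost. This takes the place of the repeated use of Ramsey's Theorem.

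\section{Preliminaries}
\label{sec:prelim}

Graphs are finite and simple unless they are called multigraphs. Vectors and matrices are over $\mathrm{GF}(2)$, and sets are identified with their characteristic vectors. The graph under discussion is usually called $G$, with vertex set $V$ and adjacency matrix $A$. We write $N[X]$ for the set consisting of $X$ and all neighbours of vertices in $X$. A \emph{coclique} is a set of pairwise non-adjacent vertices.

\subsection*{Vertex-minors}
\emph{Local complementation} at $v$ toggles the adjacency of every pair of neighbours of $v$; the result is denoted by $G*v$. A \emph{vertex-minor} of $G$ is an induced subgraph of a graph obtained from $G$ by local complementations. By \emph{complementing in $Y$} we mean performing a sequence of local complementations at vertices of $Y$, and \emph{complementing outside $D$} means complementing in $V\del D$. Complementing in $Y$ commutes with deleting vertices outside $Y$, and it changes no adjacency of a vertex outside $N[Y]$.

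The \emph{pivot} on an edge $uv$ is $G\times uv=G*u*v*u$. It toggles the pairs whose ends lie in two different sets among $N(u)\cap N(v)$, $N(u)\del N[v]$, and $N(v)\del N[u]$, and then exchanges the names of $u$ and $v$; see~\cite[Proposition~2.1]{Oum}. Iterating this gives the following well-known formula; see~\cite{GO}.

\begin{lemma}
\label{ppt}
If $A=\begin{psmallmatrix}M&B\\B^{T}&C\end{psmallmatrix}$ and $M$ is nonsingular, then
$$\begin{pmatrix}M^{-1}&M^{-1}B\\B^{T}M^{-1}&C+B^{T}M^{-1}B\end{pmatrix}$$
is the adjacency matrix of a graph obtained from $G$ by pivots.
\end{lemma}

For $v\notin X$, the \emph{trace} of $v$ on $X$ is the vector $N(v)\cap X$. Two distinct vertices $l,l'\notin X$ with the same trace are \emph{twins over $X$}. \emph{Switching} on them means replacing $G$ by $G\times ll'$ if they are adjacent, and by $G*l*l'$ if they are not. The next lemma is immediate from the descriptions of these operations.

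\begin{lemma}
\label{twins}
Switching on twins $l,l'$ over $X$ does not change $G[X]$. If $w\notin X\cup\{l,l'\}$ is adjacent to exactly one of $l$ and $l'$, then the switch adds the trace of $l$ on $X$ to the trace of $w$ on $X$.
\end{lemma}

For $Z\subseteq V$, let $\Odd(Z)$ be the set of vertices with an odd number of neighbours in $Z$, and let $\supp(Z)=Z\cup\Odd(Z)$. The next two facts are standard in the theory of isotropic systems.

\begin{lemma}
\label{support}
Let $y\in V$ and $Z\subseteq V$. Put $Z'=Z+\{y\}$ if $y\in\Odd(Z)$, and $Z'=Z$ otherwise. Then $\Odd_{G*y}(Z')=\Odd_G(Z)+(N(y)\cap Z)$ and $\supp_{G*y}(Z')=\supp_G(Z)$.
\end{lemma}
\begin{proof}
With $n=N(y)$, the adjacency matrix of $G*y$ is $A+nn^{T}+\operatorname{diag}(n)$. Multiplying it by $Z'=Z+(n\cdot Z)\{y\}$ gives the first equality, which implies the second.
\end{proof}

\begin{lemma}
\label{realize}
If $v\in Z$ and $Y=\supp(Z)$, then by complementing outside $\{v\}$ we can arrange that $N[v]\subseteq Y$.
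\end{lemma}
\begin{proof}
Over all graphs obtained by complementing outside $\{v\}$, choose a smallest set $Z$ with $v\in Z$ and $\supp(Z)\subseteq Y$. Suppose that $z\in Z\del\{v\}$. If $z\in\Odd(Z)$, then Lemma~\ref{support} at $z$ contradicts minimality. If $N(z)\subseteq Y$, then $Z\del\{z\}$ contradicts minimality. So $z\notin\Odd(Z)$ and $z$ has a neighbour $y\notin Y$. In $G*y$ the set $Z$ has the same support and $z\in\Odd(Z)$, so the first case applies. Hence $Z=\{v\}$.
\end{proof}

\subsection*{Cut-rank and rank-width}
The \emph{cut-rank} of $Z\subseteq V$ is $\rho_G(Z)=\rk A[Z,V\del Z]$. It is unchanged by local complementation~\cite[Proposition~2.6]{Oum}. A \emph{rank-decomposition} is a tree with leaf set $V$ whose other vertices have degree three. Each of its edges splits $V$ into two sets, and its \emph{width} is the largest cut-rank of a set arising in this way. The \emph{rank-width} of $G$ is the least width of a rank-decomposition (zero if $|V|\le1$). It does not increase under taking vertex-minors.

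A set $W$ is \emph{well-linked} if $\rho(Z)\ge\min(|W\cap Z|,|W\del Z|)$ for all $Z\subseteq V$. We access rank-width through a theorem of Oum and Seymour.

\begin{theorem}\cite[Theorem~5.2]{OS}
\label{welllinked}
For $k\ge2$, a graph of rank-width greater than $k$ has a well-linked set of size $k$.
\end{theorem}

\section{Circle graphs}
\label{sec:circle}

Consider a cyclic word in which each symbol occurs twice. Its \emph{circle graph} has the symbols as vertices, with $a$ and $b$ adjacent when they occur in the cyclic order $abab$. Reversing the subword between the two occurrences of $v$ amounts to local complementation at $v$.

Let $F$ be a maximal forest in a multigraph $\Gamma$, and for $e\in E(\Gamma)\del F$ let $C_e$ be the unique cycle in $F\cup\{e\}$. The corresponding \emph{fundamental graph} is the bipartite graph on $E(\Gamma)$ in which $f\in F$ is adjacent to $e\notin F$ when $f\in C_e$. If $\Gamma'$ is a minor of $\Gamma$, then each fundamental graph of $\Gamma'$ is a vertex-minor of each fundamental graph of $\Gamma$; see~\cite[Section~3]{Oum}. De Fraysseix~\cite{dF} proved that every bipartite circle graph is a fundamental graph of a planar multigraph.

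A \emph{wall} is the bipartite graph formed by a parallelogram of hexagons in the hexagonal tiling of the plane. Its hexagons generate its cycle space, and two hexagons are either disjoint or meet in one edge. Properly colour the hexagons of the tiling with $1,2,3$, and give each edge the colour missing from the two hexagons containing it. This is a proper edge-colouring in which each hexagon alternates between two colours.

This section reduces all circle graphs to walls. That every circle graph is a vertex-minor of a bipartite one is due to Brijder and Traldi~\cite{BT}. As we need a bound on the size, we give a proof, using an argument of Dehn~\cite{Dehn}.

\begin{lemma}
\label{wall}
For each $h$ there is a wall $\Gamma_h$ with $O(h^4)$ vertices such that every $h$-vertex circle graph is a vertex-minor of every fundamental graph of every subdivision of $\Gamma_h$.
\end{lemma}
\begin{proof}
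Let $H$ be given by a cyclic word, and place its symbols at distinct points of the plane. Draw a closed polygonal curve with $4h$ segments that visits these points in the given order, crosses itself at each of them, and is otherwise in general position. It has $O(h^2)$ crossings. The order in which it visits all of them is a cyclic word whose circle graph has $H$ as an induced subgraph.

For each crossing in turn, reverse the part of the curve between its two visits. This is a local complementation. It turns that crossing into a point of touching and has no effect on whether the other double points are crossings. In the end the curve can be pulled apart into a simple closed curve, each double point becoming a short arc inside or outside it. Arcs on the same side are not interlaced, so the resulting circle graph is bipartite.

Thus $H$ is a vertex-minor of a fundamental graph of a planar multigraph with $O(h^2)$ edges. A planar multigraph with $m$ edges and no isolated vertices is a minor of a square grid with $O(m^2)$ vertices~\cite{RST}, and hence of a wall with $O(m^2)$ vertices.
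\end{proof}

\section{Connectivity}
\label{sec:conn}

For disjoint $S,T\subseteq V$, let $\kappa_G(S,T)$ be the minimum of $\rho_G(Z)$ over all $Z$ with $S\subseteq Z\subseteq V\del T$. Deleting a vertex, whether or not it is in $S\cup T$, lowers this quantity by at most one.

\begin{theorem}\cite[Lemma~4.4]{Oum}
\label{ways}
If $v\notin S\cup T$, then $\kappa_G(S,T)$ equals $\kappa_{G-v}(S,T)$ or $\kappa_{(G*v)-v}(S,T)$. If also $v'\in N(v)$, then it equals $\kappa_{G-v}(S,T)$ or $\kappa_{(G\times vv')-v}(S,T)$.
\end{theorem}

Call $G$ \emph{$u$-simple} if, in every vertex-minor of $G$ and for every set $X$ of its vertices, the vertices outside $X$ have at most $(|X|+1)^u$ distinct traces on $X$. The proof of the next lemma is the first step in the proof of the Disentangling Lemma of~\cite{GKMW}.

\begin{lemma}
\label{disentangle}
Let $X,S,T,R$ be disjoint sets of vertices in a $u$-simple graph $G$, and let $\kappa=\kappa_{G[S\cup T\cup R]}(S,T)$. By complementing in $R$ we can obtain a graph with the same subgraph on $X$ in which $\rk A[S,T]\ge\kappa-(|X|+1)^u$.
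\end{lemma}
\begin{proof}
We use induction on $|R|$. If $R$ contains no twins over $X$, then $|R|\le(|X|+1)^u$, and we are done since $\kappa\le\rk A[S,T\cup R]$. Otherwise let $G'$ be obtained by switching on twins $v,v'\in R$, so that $G'[X]=G[X]$. Let $U=S\cup T\cup(R\del\{v\})$. By Theorem~\ref{ways} and the invariance of cut-rank, $\kappa_{G[U]}(S,T)$ or $\kappa_{G'[U]}(S,T)$ equals $\kappa$. Apply the induction hypothesis to $G$ or $G'$, with $R\del\{v\}$ in place of $R$.
\end{proof}

We also need to measure how strongly a set is attached to the highly connected part of a graph, after some vertices have been deleted. What follows is a version of the matroid of a tangle; see~\cite{GGRW}.

For the rest of this section, and in Section~\ref{sec:build}, let $\mu$ be a positive integer and let $W$ be a well-linked set of size $16\mu$ in $G$. A set is \emph{small} if it contains at most $4\mu$ vertices of $W$. For disjoint $D,X\subseteq V$, define
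$$\tau_D(X)=\min\bigl(\{\mu\}\cup\{\rho_{G-D}(Z): X\subseteq Z\subseteq V\del D,\ Z\text{ small}\}\bigr).$$
We write $\tau$ for $\tau_\emptyset$, and call $D$ \emph{thin} if $\tau(D)<\mu$. Subsets of thin sets are thin. Local complementation preserves thinness and the well-linkedness of $W$, and complementing outside $D$ preserves $\tau_D$.

\begin{lemma}
\label{sides}
Let $D$ be thin and let $Z\subseteq V\del D$ with $\rho_{G-D}(Z)\le\mu$. Then $Z$ or $V\del(D\cup Z)$ is small. Moreover, if $|Z\cap W|\le8\mu$, then $Z$ is small.
\end{lemma}
\begin{proof}
Take a small set $D'\supseteq D$ with $\rho(D')<\mu$. Since $W$ is well-linked, $|D'\cap W|<\mu$. Also $\rho(Z\cup D')\le\rho_{G-D}(Z)+\rho(D')<2\mu$. So either $Z\cup D'$ or its complement has fewer than $2\mu$ vertices of $W$. In the first case $Z$ is small. In the second, fewer than $3\mu$ vertices of $W$ lie outside $Z$.
\end{proof}

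\begin{lemma}
\label{tau}
Let $D,X,Y$ be disjoint sets, with $D$ thin. Then:
\begin{enumerate}
\item $\tau_{D\cup Y}(X)\le\tau_D(X)\le\tau_D(X\cup Y)$ and $\tau_D(X)\le|X|$;
\item $\tau_D(X\cup Y)\le\tau_{D\cup Y}(X)+\tau_{D\cup X}(Y)\le\tau_D(X)+\tau_{D\cup X}(Y)$;
\item $\kappa_{G-D}(X,Y)\ge\min(\tau_D(X),\tau_D(Y))$;
\item if $D\cup Y$ is thin, then $B\mapsto\tau_{D\cup(Y\del B)}(B)$ is the rank function of a matroid on $Y$;
\item exactly one component of $G-D$ is not small.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) is clear, and (3) follows from Lemma~\ref{sides}. For (2) we may assume that the middle expression is less than $\mu$. Let $Z_1$ and $Z_2$ attain its two terms. In the matrix for the cut $Z_1\cup Z_2$ of $G-D$, the rows in $Z_1$ have rank at most $\tau_{D\cup Y}(X)$ and the rows in $Z_2$ have rank at most $\tau_{D\cup X}(Y)$. By Lemma~\ref{sides}, $Z_1\cup Z_2$ is small.

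For (4), call the function $g$. By (1) it is monotone, $g(B)\le|B|$, and $g(B)<\mu$. For $i\in\{1,2\}$ let $Z_i$ attain $g(B_i)$, and put $C_i=V\del(D\cup Y\cup Z_i)$. The submodular inequality for matrix rank gives
$$g(B_1)+g(B_2)\ge\rk A[Z_1\cup Z_2,\,C_1\cap C_2]+\rk A[Z_1\cap Z_2,\,C_1\cup C_2].$$
The second term is at least $g(B_1\cap B_2)$. The first is at least $g(B_1\cup B_2)$, because either it is at least $\mu$, or $Z_1\cup Z_2$ is small by Lemma~\ref{sides}.

For (5), every union of components has cut-rank zero in $G-D$. If all components were small, then repeated use of Lemma~\ref{sides} would show that $V\del D$ is small, which it is not. If one component is not small, then the union of the others is small.
\end{proof}

We refer to (2) as the \emph{chain inequality}. In particular, $\tau(D\cup X)\le\tau(D)+\tau_D(X)$.

\section{Ramsey theory}
\label{sec:ramsey}

A set $X$ is \emph{shattered} if each of its subsets is the trace of a vertex outside $X$. It follows easily from Ramsey's Theorem that a huge shattered set yields any given graph as a vertex-minor. We need a set of polynomial size to suffice.

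\begin{lemma}
\label{vc}
There is a function $u_{\ref{vc}}(h)=O(h^7)$ such that, for each graph $H$ with $h\ge2$ vertices, every graph that does not have $H$ as a vertex-minor is $u_{\ref{vc}}(h)$-simple.
\end{lemma}
\begin{proof}
Define
$$q\coloneqq\binom h2+1,\qquad r\coloneqq32q^3,\qquad u_{\ref{vc}}(h)\coloneqq hr.$$
By the Sauer--Shelah Lemma~\cite{Sauer,Shelah}, if a family of subsets of $X$ has more than $(|X|+1)^u$ members, then its intersections with some $u$-element set give all subsets of that set. So it suffices to show that a graph with a shattered set of size $hr$ has $H$ as a vertex-minor.

Split the shattered set into blocks $B_1,\dots,B_r$, each identified with $V(H)$. Let the symbols $1,\dots,q$ name the empty set and the two-element subsets of $V(H)$. For each $x\in\{1,\dots,q\}^r$, choose a vertex outside the blocks whose trace on each $B_b$ is named by $x_b$, and call this vertex $x$.

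\begin{claim}
There are a block $B_b$ and a clique or coclique of chosen vertices in which every symbol occurs as the $b$th coordinate.
\end{claim}
\begin{proof}
We maintain a pool, initially consisting of all chosen vertices, and counters $n_i(b)$ for $i\in\{0,1\}$ and $1\le b\le r$, initially zero. A vertex of the pool has \emph{type} $1$ if it is adjacent to at least half of the others, and type $0$ otherwise. In one step, choose a type $i$ held by at least half of the pool. Select a vertex $x$ of type $i$ with $x_b=n_i(b)+1$ for at least $r/(2q)$ values of $b$, and increase those counters by one. Replace the pool by the neighbours of $x$ in it if $i=1$, and by the non-neighbours of $x$ other than $x$ if $i=0$. Stop when a counter reaches $q$.

There are at most $2q^2$ steps of each type. Thus, before each step, the vertices of the chosen type number at least $2^{-4q^2-1}q^r$. By the Chernoff bound, at most $e^{-r/(8q)}q^r=e^{-4q^2}q^r$ vectors agree with a given vector in fewer than $r/(2q)$ coordinates. This is a smaller number, so $x$ can always be selected. If $n_i(b)$ reaches $q$, then the selected vertices of type $i$ satisfy the claim.
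\end{proof}

Keep one vertex for each symbol. If they form a clique, complement at the one with empty trace on $B_b$. Now the others form a coclique whose traces on $B_b$ are the two-element subsets. Complementing at a suitable subset of them turns $G[B_b]$ into $H$.
\end{proof}

The next result, which is not needed later, is the obstacle described in the introduction.

\begin{proposition}
\label{barrier}
Let $r\ge1$. If every graph without the edgeless $n$-vertex graph as a vertex-minor has rank-width at most $r$, then $R_{\mathrm{vm}}(n)\le2rn$.
\end{proposition}
\begin{proof}
We show by induction on $n$ that a graph with rank-width at most $r$ and at least $2rn$ vertices has an edgeless $n$-vertex vertex-minor. Root a rank-decomposition by subdividing an edge, and take a lowest node with more than $r$ leaves below it. These leaves form a set $Y$ with $\rho(Y)\le r<|Y|\le2r$. The rows of $A[Y,V\del Y]$ are dependent, so some non-empty $Z$ has $\supp(Z)\subseteq Y$. By Lemma~\ref{realize} we may assume that $N[v]\subseteq Y$ for some $v$. Apply the induction hypothesis to $G-Y$ and add $v$.
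\end{proof}

\section{Building a switchboard}
\label{sec:build}

The proof of Theorem~\ref{main} passes through the following structure. This section finds it in a graph of large rank-width, and the next section extracts circle graphs from it.

\begin{definition}[Switchboards]
A \emph{$(t,s)$-switchboard} in $G$ is a tuple $(I,P_1,\dots,P_t,R)$ of disjoint sets of vertices such that
\begin{enumerate}
\item $I$ is a $t$-vertex coclique with no neighbours in $R$,
\item for each $a$, all vertices of $P_a$ have the same trace $\alpha_a$ on $I$, and $\alpha_1,\dots,\alpha_t$ are linearly independent, and
\item $\kappa_{G[P_a\cup P_b\cup R]}(P_a,P_b)\ge s$ for all $a\ne b$.
\end{enumerate}
\end{definition}

We continue to use $W$, $\mu$, and $\tau$ from Section~\ref{sec:conn}. One source of switchboards is a set of vertices whose neighbourhoods cannot be made small.

\begin{definition}[Heavy sets]
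Let $D$ be thin. A set $C\subseteq V\del D$ is \emph{$\sigma$-heavy over $D$} if $\tau_D(\supp_{G-D}(Z))\ge\sigma$ for every $Z\subseteq V\del D$ that meets $C$.
\end{definition}

Subsets of such a set $C$ are again $\sigma$-heavy over $D$. By Lemma~\ref{support}, the property is preserved by complementing outside $D\cup C$.

\begin{lemma}
\label{heavy}
There are functions $k_{\ref{heavy}}(t,s)$ and $\sigma_{\ref{heavy}}(t,s,u)$ such that, if $G$ is $u$-simple and some set of size $k_{\ref{heavy}}(t,s)$ is $\sigma_{\ref{heavy}}(t,s,u)$-heavy over a thin set $D$, then a vertex-minor of $G$ contains a $(t,s)$-switchboard.
\end{lemma}
\begin{proof}
Define
\begin{align*}
m&\coloneqq2^{t^2+1}s, & k_{\ref{heavy}}(t,s)&\coloneqq3^t(m+1),\\
x&\coloneqq t+(t+1)m, & \sigma=\sigma_{\ref{heavy}}(t,s,u)&\coloneqq2x+2(x+1)^u+1.
\end{align*}

We first select $I$, one vertex at a time, from a pool $\Pi$ that is initially the given heavy set. If $\Pi$ is a coclique, move any of its vertices to $I$. Otherwise take an edge $cc'$ in $\Pi$. At least $(|\Pi|-2)/3$ of the other vertices of $\Pi$ are non-adjacent to $c$, or are non-adjacent to $c'$, or are adjacent to both. In the last case they become non-adjacent to $c$ after complementing at $c'$. Accordingly, move $c$ or $c'$ to $I$ and let those vertices be the new pool. After $t$ steps we have a $t$-vertex coclique $I$ and an $m$-vertex set $C_0$ with no neighbours in $I$, such that $I\cup C_0$ is $\sigma$-heavy over $D$.

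\begin{claim}
\label{add}
Let $I\cup C_0\subseteq X\subseteq V\del D$ with $|X|\le x$, and let $\Phi\subseteq I$ and $\Psi\subseteq C_0$ be non-empty. By complementing outside $D\cup X$, without changing $G[X]$, we can obtain a vertex in $(\Odd(\Phi)\cap\Odd(\Psi))\del(D\cup X)$.
\end{claim}
\begin{proof}
Let $S=\Odd(\Phi)\del(D\cup X)$ and $T=\Odd(\Psi)\del(D\cup X)$. We may assume that they are disjoint. Heaviness gives $\tau_D(S\cup X)\ge\sigma$, so $\tau_D(S)\ge\sigma-x$, and the same holds for $T$. By Lemma~\ref{tau}(3), we have $\kappa_{G-(D\cup X)}(S,T)\ge\sigma-2x$.

Apply Lemma~\ref{disentangle} with $R=V\del(D\cup X\cup S\cup T)$. Each vertex of $R$ has an even number of neighbours in $\Phi$ and in $\Psi$. Hence complementing in $R$ does not change these two parities for any vertex outside $X$. Afterwards $\rk A[S,T]>(x+1)^u$. So $T$ contains twins $l,l'$ over $X$ with different traces on $S$. Let $w\in S$ be adjacent to exactly one of them. By Lemma~\ref{twins}, after switching on $l,l'$ the vertex $w$ is as required.
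\end{proof}

Start with $X=I\cup C_0$. For $a=1,\dots,t$ we construct $P_a$ and $C_a\subseteq C_{a-1}$ as follows. Choose a non-empty $\Phi\subseteq I$ orthogonal to $\alpha_1,\dots,\alpha_{a-1}$. Apply Claim~\ref{add} $|C_{a-1}|$ times, each time adding the new vertex to $X$. For each application, take a non-empty $\Psi\subseteq C_{a-1}$ orthogonal to the traces of the vertices found so far in round $a$. This gives $|C_{a-1}|$ vertices of $\Odd(\Phi)$ whose traces on $C_{a-1}$ are linearly independent.

Let $P_a$ consist of at least $2^{-t}|C_{a-1}|$ of them with a common trace $\alpha_a$ on $I$. As $\alpha_a$ is not orthogonal to $\Phi$, it is independent of $\alpha_1,\dots,\alpha_{a-1}$. Choose $C_a\subseteq C_{a-1}$ so that $A[P_a,C_a]$ is square and nonsingular. Throughout, $|X|\le x$ and $I\cup C_0$ remains $\sigma$-heavy over $D$.

Put $R=C_t$. Then $|R|\ge2s$, and the columns of each $A[P_a,R]$ are independent. A cut of $G[P_a\cup P_b\cup R]$ that separates $P_a$ from $P_b$ separates at least half of $R$ from one of these two sets, so it has rank at least $s$.
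\end{proof}

The other source of switchboards is a sequence of vertices with neighbourhoods of rapidly decreasing size. We obtain such vertices by contracting induced paths.

\begin{lemma}
\label{path}
Let $Q$ be the vertex set of an induced path in $G-D$, and let $L=N[Q]\del D$. Suppose that $D\cup L$ is thin and $\tau_D(L)\ge4\sigma>0$. By complementing in $Q$ we can obtain a vertex $c\in Q$ and a set $P\subseteq N(c)\cap L$ such that $N[c]\subseteq D\cup L$ and $\tau_{(D\cup L)\del P}(P)\ge\sigma$.
\end{lemma}
\begin{proof}
Let $Y=L\del Q$. Since $\tau_{D\cup Y}(Q)=0$, the chain inequality gives $\tau_{D\cup Q}(Y)\ge4\sigma$. Let $B$ be a basis of the matroid on $Y$ given by Lemma~\ref{tau}(4), with $D\cup Q$ in place of $D$. Then $|B|\ge4\sigma$, and $\tau_{(D\cup L)\del P}(P)=|P|$ for each $P\subseteq B$.

The path has two colour classes, and at least half of the vertices of $B$ have a neighbour in one of them. Let $Z$ consist of a uniformly random subset of that class together with all of the other class. For some outcome, $P=B\cap\Odd(Z)$ has size at least $\sigma$.

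Consecutive members of $Z$ are at distance at most two along the path. Let $z$ and $z'$ be the last two. If they are adjacent, complement at $z'$. Otherwise, pivot on the edge joining $z'$ to the vertex between them. Either operation adds the trace of $z'$ on $Y$ to that of $z$. It changes neither the path up to $z$ nor the neighbourhoods of the vertices before $z$. Discard $z'$ from $Z$ and repeat. In the end, the first vertex $c$ of $Z$ is adjacent to all of $P$.

Only pairs inside $N[Q]$ have been toggled. Hence $N[c]\subseteq D\cup L$, and the graph $G-((D\cup L)\del P)$ has changed only inside $P$, which does not affect $\tau_{(D\cup L)\del P}(P)$.
\end{proof}

The next proof adapts the path argument of Gy\'arf\'as~\cite{Gyarfas}. The difference is that we are allowed to change the graph at each step.

\begin{lemma}[Hub Lemma]
\label{hub}
Let $k$ and $\sigma$ be positive integers and let $D_0\subseteq V$ satisfy $\tau(D_0)+20k\sigma<\mu$. By complementing outside $D_0$ we can obtain a graph in which either
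\begin{enumerate}
\item there are $M\subseteq V\del D_0$, $c\in M$, and $P\subseteq M\cap N(c)$ such that
$$N[c]\subseteq D_0\cup M,\qquad\tau_{D_0}(M)\le20k\sigma,\qquad\tau_{(D_0\cup M)\del P}(P)\ge\sigma;\quad\text{or}$$
\item some $k$-vertex set is $\sigma$-heavy over a thin set.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that (1) cannot be achieved. The sets that we delete below are all thin, by the chain inequality and the hypothesis on $D_0$.

\begin{claim}
\label{oneheavy}
Let $D\supseteq D_0$ with $\tau_{D_0}(D\del D_0)\le4k\sigma$. By complementing outside $D$ we can obtain a set $L\subseteq V\del D$ with $\tau_D(L)<4\sigma$ and a vertex $v$ such that $\{v\}$ is $5k\sigma$-heavy over $D\cup L$.
\end{claim}
\begin{proof}
We grow an induced path $v_1,\dots,v_j$ in $G-D$. With $L_j=N[\{v_1,\dots,v_{j-1}\}]\del(D\cup\{v_j\})$, we maintain that $\tau_D(L_j)<4\sigma$ and that $v_j$ lies in the component of $G-(D\cup L_j)$ that is not small. We can start by Lemma~\ref{tau}(5), with $L_1=\emptyset$.

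If $\{v_j\}$ is $5k\sigma$-heavy over $D\cup L_j$, we stop. Otherwise, by Lemma~\ref{realize} applied in $G-(D\cup L_j)$, we can complement outside $D\cup L_j\cup\{v_j\}$ so that
$$\tau_{D\cup L_j}\bigl(N[v_j]\del(D\cup L_j)\bigr)<5k\sigma.$$
This changes neither the neighbourhoods of $v_1,\dots,v_{j-1}$ nor the vertex sets of the components of $G-(D\cup L_j)$. Put $L=N[\{v_1,\dots,v_j\}]\del D$. By the chain inequality, $\tau_D(L)\le9k\sigma$. If $\tau_D(L)\ge4\sigma$, then Lemma~\ref{path} gives outcome (1) with $M=(D\del D_0)\cup L$. Hence $\tau_D(L)<4\sigma$.

The component of $G-(D\cup L)$ that is not small lies in the component of $G-(D\cup L_j)$ containing $v_j$. So it has a neighbour $v_{j+1}$ in $N(v_j)\del(D\cup L_j)$. This vertex extends the induced path, and $L_{j+1}=L\del\{v_{j+1}\}$ has the required properties. As the path cannot grow forever, we eventually stop.
\end{proof}

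Apply the claim $k$ times. We obtain $D_0\subseteq D_1\subseteq\dots\subseteq D_k$ and vertices $c_i\in D_i\del D_{i-1}$ such that $\tau_{D_{i-1}}(D_i\del D_{i-1})\le4\sigma$ and $\{c_i\}$ is $5k\sigma$-heavy over $D_i'=D_i\del\{c_i\}$. Later applications only complement outside $D_i$, so they preserve these properties.

Let $C=\{c_1,\dots,c_k\}$ and $D=D_k\del C$. Suppose that $Z\subseteq V\del D$ meets $C$, let $i$ be least with $c_i\in Z$, and let $S=\supp_{G-D}(Z)$. Then $Z$ is disjoint from $D_i'$, and its support in $G-D_i'$ is contained in $(D_k\del D_i')\cup(S\del C)$. Therefore
$$5k\sigma\le\tau_{D_i'}(D_k\del D_i')+\tau_{D_k}(S\del C)\le1+4(k-1)\sigma+\tau_D(S).$$
Thus $\tau_D(S)\ge\sigma$, and (2) holds.
\end{proof}

We are now ready for the main result of the section.

\begin{lemma}
\label{build}
There is a function $r_{\ref{build}}(t,s,u)$, with
$$\log r_{\ref{build}}(t,s,u)=O\bigl((t+u)(t^2+\log s)\bigr),$$
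such that every $u$-simple graph of rank-width greater than $r_{\ref{build}}(t,s,u)$ has a vertex-minor containing a $(t,s)$-switchboard.
\end{lemma}
\begin{proof}
Define
\begin{align*}
k&\coloneqq k_{\ref{heavy}}(t,s),\\
\sigma_t&\coloneqq\max\bigl(\sigma_{\ref{heavy}}(t,s,u),\,2^{t+1}s\bigr),\\
\sigma_a&\coloneqq2^{t+1}\cdot20kt\,\sigma_{a+1}\qquad\text{for }a=t-1,\dots,1,\\
\mu&\coloneqq20kt\,\sigma_1+1,\quad\text{and}\\
r_{\ref{build}}(t,s,u)&\coloneqq16\mu.
\end{align*}
The estimate holds since $\log k=O(t^2+\log s)$ and $\log\sigma_t=O(u(t^2+\log s))$. By Theorem~\ref{welllinked} there is a well-linked set $W$ of size $16\mu$.

Put $D_0=\emptyset$. For $a=1,\dots,t$, apply the Hub Lemma to $D_{a-1}$, $k$, and $\sigma_a$. If its second outcome occurs, Lemma~\ref{heavy} finishes the proof. So assume that it gives $M_a$, $c_a$, and $P_a$ as in the first outcome, and put $D_a=D_{a-1}\cup M_a$. The chain inequality gives $\tau(D_a)\le20k(\sigma_1+\dots+\sigma_a)$, so the process can continue and $D_t$ is thin. Later rounds complement outside $D_a$, and so preserve the conclusions of round $a$.

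Let $I=\{c_1,\dots,c_t\}$ and $R=V\del D_t$. Since $N[c_a]\subseteq D_a$, the set $I$ is a coclique with no neighbours in $R$. Partition $P_a$ according to traces on $I$. By Lemma~\ref{tau}(4), some part $P_a'$ has $\tau_{D_a\del P_a'}(P_a')\ge2^{-t}\sigma_a$. Its vertices are adjacent to $c_a$ and to none of $c_1,\dots,c_{a-1}$, so the traces of $P_1',\dots,P_t'$ are linearly independent.

Apply the first inequality of Lemma~\ref{tau}(2) with $D=D_a\del P_a'$, $X=P_a'$, and $Y=D_t\del D_a$. It gives
$$\tau_{D_t\del P_a'}(P_a')\ge2^{-t}\sigma_a-\tau_{D_a}(D_t\del D_a)\ge2^{-t}\sigma_a-20k\sum_{b>a}\sigma_b\ge2^{-t-1}\sigma_a\ge s.$$
For $a\ne b$, parts (1) and (3) of Lemma~\ref{tau}, with $D=D_t\del(P_a'\cup P_b')$, now show that $\kappa_{G-D}(P_a',P_b')\ge s$. Hence $(I,P_1',\dots,P_t',R)$ is a $(t,s)$-switchboard.
\end{proof}

\section{Extracting a circle graph}
\label{sec:extract}

Our first step turns a switchboard into a representation of the cycle matroid of $K_t$.

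\begin{definition}[Clique patterns]
A \emph{$K_t$-pattern} in $G$ consists of a coclique $I$, linearly independent vectors $\alpha_1,\dots,\alpha_t\subseteq I$, and, for each edge $e=ab$ of $K_t$, a vertex $w_e\notin I$ with trace $\alpha_a+\alpha_b$ on $I$. Its \emph{form} is the alternating bilinear form $\beta$ on the edge space of $K_t$ given by $\beta(e,f)=A[w_e,w_f]$.
\end{definition}

\begin{lemma}
\label{pattern}
There is a function $s_{\ref{pattern}}(t,u)=2^{O(ut^2)}$ such that every $u$-simple graph containing a $(t,s_{\ref{pattern}}(t,u))$-switchboard has a vertex-minor containing a $K_t$-pattern.
\end{lemma}
\begin{proof}
Define
$$m\coloneqq\binom t2,\quad q\coloneqq2^m+1,\quad x\coloneqq t+2mq,\quad s_{\ref{pattern}}(t,u)\coloneqq x+(q+1)(x+1)^u.$$
Let $(I,P_1,\dots,P_t,R)$ be the switchboard, and list the edges of $K_t$ as $e_1,\dots,e_m$. Complementing in $R$ preserves the switchboard and the vectors $\alpha_a$. We make two passes through the list.

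Put $X_1=I$. For $j=1,\dots,m$, with $e_j=ab$, apply Lemma~\ref{disentangle} to $X_j$, $S=P_a\del X_j$, $T=P_b\del X_j$, and $R$. As $|X_j|\le x$, we obtain $\rk A[S,T]\ge q(x+1)^u$ without changing $G[X_j]$. So there are $q$-element sets $S_j\subseteq S$ and $T_j\subseteq T$ such that $A[S_j,T_j]$ is nonsingular and the vertices of $S_j$ are pairwise twins over $X_j$. Put $X_{j+1}=X_j\cup S_j\cup T_j$.

Now consider $j=m,\dots,1$, again with $e_j=ab$. Suppose that $w_{e_i}\in T_i$ has the required trace on $I$ for each $i>j$, and that $G[X_{j+1}]$ is as it was at the end of the first pass. Let $X=X_j\cup\{w_{e_i}:i>j\}$. Since $q>2^m$, the set $S_j$ contains twins $l,l'$ over $X$. Some vertex $w_{e_j}\in T_j$ is adjacent to exactly one of them. Switch on $l,l'$. By Lemma~\ref{twins}, this preserves $G[X]$ and gives $w_{e_j}$ the trace $\alpha_a+\alpha_b$ on $I$.
\end{proof}

We have no control over the form of the pattern. However, only its values on cycles matter.

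\begin{lemma}
\label{fundamental}
Suppose that $G$ has a $K_t$-pattern with form $\beta$. Let $\Gamma$ be a subgraph of $K_t$ with a maximal forest $F$. Then $G$ has as a vertex-minor the graph obtained from the fundamental graph of $\Gamma$ and $F$ by joining those pairs $e,f\in E(\Gamma)\del F$ for which $\beta(C_e,C_f)=1$.
\end{lemma}
\begin{proof}
Identify $e$ with $w_e$. The traces of the members of $F$ are independent, so $B=A[I',F]$ is square and nonsingular for some $I'\subseteq I$. With $C=A[F,F]$, the principal submatrix on $I'\cup F$ and its inverse are
$$M=\begin{pmatrix}0&B\\B^T&C\end{pmatrix}\quad\text{and}\quad M^{-1}=\begin{pmatrix}B^{-T}CB^{-1}&B^{-T}\\B^{-1}&0\end{pmatrix}.$$
For $e\in E(\Gamma)\del F$, put $p_e=C_e\del\{e\}$ and $c_e=A[F,e]$. The column of $e$ on $I'\cup F$ is $(Bp_e,\,c_e)$, which $M^{-1}$ maps to $(B^{-T}(Cp_e+c_e),\,p_e)$. So, in the graph given by Lemma~\ref{ppt}, the set $F$ is a coclique, the trace of $e$ on $F$ is $p_e$, and the entry for $e,f\in E(\Gamma)\del F$ is
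$$\beta(e,f)+p_f^T(Cp_e+c_e)+c_f^Tp_e=\beta(e+p_e,\,f+p_f)=\beta(C_e,C_f).\qedhere$$
\end{proof}

In the next two lemmas, ``disjoint'' means vertex-disjoint. The first lemma says that a form can either be used to build any graph, or be made to vanish on pairs of disjoint cycles. Its last step is a rerouting argument of the kind used by Alon and Krivelevich~\cite{AK} for divisible subdivisions.

\begin{lemma}
\label{dichotomy}
There is a function $t_{\ref{dichotomy}}(h,n)=O(h^3+h^2n^2)$ with the following property. Let $H$ be a graph on $\{1,\dots,h\}$, where $h\ge2$, let $t\ge t_{\ref{dichotomy}}(h,n)$, and let $\beta$ be an alternating form on the edge space of $K_t$. Then $K_t$ contains either
\begin{enumerate}
\item disjoint cycles $C_1,\dots,C_h$ such that $\beta(C_i,C_j)=1$ if and only if $ij\in E(H)$, or
\item a subdivision of $K_n$ in which every two disjoint cycles are orthogonal under $\beta$.
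\end{enumerate}
\end{lemma}
\begin{proof}
Define
\begin{gather*}
r\coloneqq2h+1,\qquad d\coloneqq2r,\qquad m\coloneqq\binom n2,\quad\text{and}\\
t_{\ref{dichotomy}}(h,n)\coloneqq6r\left(\binom h2+1\right)+3d(d+1)m+n.
\end{gather*}
To \emph{thread} a family of disjoint triangles on a path or cycle is to have it use one edge of each triangle and avoid the third vertex. Adding any of the triangles then gives another path or cycle. A \emph{coupling} of size $j$ consists of disjoint triangles $\gamma_1,\dots,\gamma_j,\gamma_1',\dots,\gamma_j'$ such that the matrix $M=(\beta(\gamma_a,\gamma_b'))_{a,b}$ is nonsingular.

\medskip\noindent{\bf Case 1:} {\em There are $\binom h2$ disjoint couplings of size $r$.}\medskip

Index them by the pairs $i<j$. Assign the unprimed triangles of the coupling for $ij$ to $i$, and the primed ones to $j$. Let $C_i$ be a cycle that threads the triangles assigned to $i$ and uses no other vertices.

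Treat the pairs $ij$ in turn. Within the coupling for $ij$, the sums of unprimed triangles that are orthogonal to all the current cycles form a subspace of codimension at most $h$. The same holds for the primed triangles. As $r>2h$, these two subspaces contain vectors $y$ and $y'$, respectively, with $\beta(y,y')=1$. Replacing $C_i$ and $C_j$ by $C_i+y$ and $C_j+y'$ changes $\beta(C_i,C_j)$ and no other product. Doing so for the appropriate pairs gives (1).

\medskip\noindent{\bf Case 2:} {\em There are not.}\medskip

Delete a maximal collection of disjoint couplings of size $r$. In what remains, take a coupling of maximum size $j<r$, with matrix $M$. Let $V_0$ be the set of vertices still unused. For an edge set $z$, put
$$\lambda_1(z)=(\beta(z,\gamma_b'))_{b\le j},\qquad\lambda_2(z)=(\beta(\gamma_a,z))_{a\le j},\qquad\lambda=(\lambda_1,\lambda_2).$$
The coupling cannot be extended, so
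$$\beta(z,z')=\lambda_1(z)^TM^{-1}\lambda_2(z')$$
for any two disjoint triangles $z,z'$ on $V_0$. Each cycle is a sum of triangles on its own vertex set, so the same identity holds for disjoint cycles on $V_0$. It therefore suffices to find a subdivision of $K_n$ on $V_0$ in which $\lambda$ vanishes on every cycle.

Given $V_i$, let $\cT_i$ be a maximal family of disjoint triangles on $V_i$ whose values under $\lambda$ are linearly independent. Obtain $V_{i+1}$ by removing their at most $3d$ vertices. Let $\Lambda_i$ be the image under $\lambda$ of the cycle space on $V_i$. By maximality,
$$\Lambda_{i+1}\subseteq\operatorname{span}\lambda(\cT_i)\subseteq\Lambda_i.$$
Since $\dim\Lambda_0\le d$, there is $i\le dm$ with $\Lambda_i=\Lambda_{i+m}$. Each of $\lambda(\cT_i),\dots,\lambda(\cT_{i+m-1})$ then spans $\Lambda_i$.

Choose $n$ branch vertices in $V_{i+m}$. Assign a different one of these $m$ families to each edge of $K_n$, and represent the edge by a path that threads its family and has no other internal vertices. Fix a spanning tree of $K_n$. For each edge outside the tree, the value of $\lambda$ on its subdivided fundamental cycle lies in $\Lambda_i$. We make this value zero by adding triangles to the path for that edge. Then (2) holds.
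\end{proof}

The second lemma is where planarity enters. It is in the spirit of van Kampen's obstruction to planarity.

\begin{lemma}
\label{wallform}
Let $\Gamma$ be a wall, let $n\ge4(4^6|V(\Gamma)|+2)$, and let $\beta$ be an alternating form on the edge space of $K_n$ under which every two disjoint cycles are orthogonal. Then $K_n$ contains a subdivision of $\Gamma$ on whose cycle space $\beta$ vanishes.
\end{lemma}
\begin{proof}
A \emph{claw} is a sequence $X=(x;x_1,x_2,x_3)$ of distinct vertices, with \emph{centre} $x$ and \emph{leaves} $x_1,x_2,x_3$. A \emph{theta} for disjoint claws $X$ and $Y$ consists of internally disjoint paths $P_1,P_2,P_3$ from $x$ to $y$, where $P_i$ begins with $xx_i$ and ends with $y_iy$. Any two of its three cycles have the same product, namely
$$\beta(P_1,P_2)+\beta(P_1,P_3)+\beta(P_2,P_3).$$
Replacing $P_1$ by $xx_1y_1y$ adds to $P_1$ either nothing or a cycle disjoint from the cycle $P_2+P_3$, so it does not change this value. The same is true of $P_2$ and $P_3$. Hence the value depends only on $X$ and $Y$, and we denote it by $s(X,Y)=s(Y,X)$.

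\begin{claim}
\label{four}
For disjoint claws $X,X',Y,Y'$,
$$s(X,Y)+s(X,Y')+s(X',Y)+s(X',Y')=0.$$
\end{claim}
\begin{proof}
For each $i$, take the path $x_i'x_iy_iy_i'$ and attach the centre of each of the four claws to its $i$th leaf. For each of these claws $U$, let $p_i(U)$ be the path in the resulting tree from the centre of $U$ to $x_i$. Put $a(U)=p_1(U)+p_2(U)$ and $b(U)=p_2(U)+p_3(U)$. For $U\in\{X,X'\}$ and $U'\in\{Y,Y'\}$, the paths $p_i(U)+p_i(U')$ form a theta, so
$$s(U,U')=\beta\bigl(a(U)+a(U'),\,b(U)+b(U')\bigr).$$
Summing over the four choices gives
$$\beta\bigl(a(X)+a(X'),\,b(Y)+b(Y')\bigr)+\beta\bigl(a(Y)+a(Y'),\,b(X)+b(X')\bigr).$$
Each term is the product of a cycle on $X\cup X'$ and a cycle on $Y\cup Y'$, and is therefore zero.
\end{proof}

Choose $4^6|V(\Gamma)|+2$ disjoint claws, and set aside two of them, $X_0$ and $Y_0$. Write $X^\pi$ for the claw obtained by permuting the leaves of $X$ by $\pi$. Classify the remaining claws $X$ by the twelve values $s(X^\pi,X_0)$ and $s(X^\pi,Y_0)$, and keep $|V(\Gamma)|$ claws from one class. For two kept claws, Claim~\ref{four} gives
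$$s(X^\pi,Y^{\pi'})=s(X^\pi,Y_0)+s(X_0,Y^{\pi'})+s(X_0,Y_0).$$
So this value depends only on $\pi$ and $\pi'$.

It is zero for some $\pi$ and $\pi'$. Suppose not, and join the leaves of four kept claws to form a subdivision of $K_4$. Let $C_0,\dots,C_3$ be the cycles corresponding to the triangles of $K_4$. Any two of them form a theta for two of the claws, suitably permuted, and so have product $1$. But then $0=\beta(C_0,C_0)=\beta(C_0,C_1+C_2+C_3)=1$.

Assign the kept claws to the vertices of $\Gamma$. Permute their leaves by $\pi$ on one side of the bipartition and by $\pi'$ on the other. Using the edge-colouring from Section~\ref{sec:circle}, represent each edge $xy$ of colour $i$ by the path $xx_iy_iy$. Disjoint hexagons become disjoint cycles, which are orthogonal. Now consider two hexagons that share an edge $xy$. Each alternates between two colours, so together they become a theta for the claws at $x$ and $y$. Their product is therefore zero as well. The hexagons generate the cycle space, so the lemma follows.
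\end{proof}

We finish by assembling the proof of the main theorem.

\begin{mainthm}
There is a constant $c$ such that, if $H$ is a circle graph with $h$ vertices, then each graph that does not have $H$ as a vertex-minor has rank-width at most $2^{ch^{37}}$.
\end{mainthm}
\begin{proof}
We may assume that $h\ge2$. Let $\Gamma_h$ be the wall from Lemma~\ref{wall}, and define
\begin{align*}
n&\coloneqq4(4^6|V(\Gamma_h)|+2)=O(h^4),\\
t&\coloneqq t_{\ref{dichotomy}}(h,n)=O(h^{10}),\\
u&\coloneqq u_{\ref{vc}}(h)=O(h^7),\\
s&\coloneqq s_{\ref{pattern}}(t,u)=2^{O(h^{27})},\quad\text{and}\\
r&\coloneqq r_{\ref{build}}(t,s,u)=2^{O(h^{37})}.
\end{align*}
Suppose that $G$ has rank-width greater than $r$ and does not have $H$ as a vertex-minor. By Lemma~\ref{vc}, it is $u$-simple. By Lemmas~\ref{build} and~\ref{pattern}, a vertex-minor of $G$ contains a $K_t$-pattern. Apply Lemma~\ref{dichotomy} to its form $\beta$.

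In the first outcome, apply Lemma~\ref{fundamental} to the union of $C_1,\dots,C_h$. The edges outside a maximal forest then induce $H$, a contradiction.

In the second outcome, pull $\beta$ back to $K_n$ by replacing each edge with its path. Lemma~\ref{wallform} then gives a subdivision of $\Gamma_h$ in $K_t$ on whose cycle space $\beta$ vanishes. By Lemma~\ref{fundamental}, a fundamental graph of this subdivision is a vertex-minor of $G$. By Lemma~\ref{wall}, so is $H$, again a contradiction.
\end{proof}

\end{document}
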